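\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\title{Persistent associatives and components of $G_2$ moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\ext}{\mathbf{e}}
\newcommand{\inn}{\mathbf{i}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\half}{{\textstyle\frac12}}
\newcommand{\quart}{{\textstyle\frac14}}

\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
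\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{constr}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\setlist{leftmargin=*}
\setlist[enumerate]{label=\textup{(\roman*)}}

\begin{document}

\begin{abstract}
Isometries of a closed $G_2$-manifold that act trivially on $H^3$ survive all
deformations. We find extra-twisted connected sums where such an isometry fixes
an associative submanifold, which is then an invariant of the component of the
moduli space. This yields two holonomy $G_2$ metrics that cannot be deformed to
each other although their $G_2$-structures are homotopic and have the same
$\bar\nu$-invariant. It also shows that one homotopy class of $G_2$-structures
can account for infinitely many components of the Teichm\"uller space.
\end{abstract}

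\maketitle

Twisted connected sums \cite{kovalev,g2m} and extra-twisted connected sums
\cite{xtcs,gn} provide far more closed $G_2$-manifolds than diffeomorphism
types. It is therefore a basic problem to decide when two holonomy $G_2$ metrics
on the same 7-manifold can be deformed to each other. In this paper we give an
obstruction of a new kind, and show that it separates metrics on which all the
known invariants agree.

Let $M$ be a closed 7-manifold with finite fundamental group. We write
$\calm(M)$ for the moduli space of holonomy $G_2$ metrics modulo
diffeomorphisms. The Teichm\"uller space $\calt(M)$ is the space of torsion-free
$G_2$-structures $\varphi \in \Omega^3(M)$ modulo diffeomorphisms isotopic to
the identity. Joyce \cite[Theorem 10.4.4]{joyce} proved that
$\varphi \mapsto [\varphi]$ is a local diffeomorphism $\calt(M) \to H^3(M;\R)$.
Two methods have been used to show that these spaces can be disconnected.
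\begin{enumerate}
\item One can show that the $G_2$-structures are not homotopic. For
2-connected $M$, Crowley and Nordstr\"om \cite{nu} classified homotopy classes
up to diffeomorphism by two invariants $\nu$ and $\xi$, and Wallis \cite{wallis}
used $\xi$ to distinguish twisted connected sums.
\item One can use the spectral refinement $\bar\nu \in \Z$ of $\nu$, due to
Crowley, Goette and Nordstr\"om \cite{eta}. It is computed for extra-twisted
connected sums in \cite{eta,gn}, and detects three components of $\calm(M)$ for
one of the manifolds in \cite{xtcs}.
\end{enumerate}
Both methods rest on index theory. It has long been hoped that associative
submanifolds could give finer information, see \cite{g2m}. The difficulty is
that an associative may become singular or vanish when the metric is deformed
\cite{joyce-count}. We exhibit associatives for which this never happens.

\begin{mainthm}\label{thm:A}
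There is a closed 2-connected 7-manifold $M$, with $b_3(M) = 97$, that admits
torsion-free $G_2$-structures $\varphi$ and $\varphi'$ such that
\begin{enumerate}
\item $\varphi$ and $\varphi'$ are homotopic,
\item $\bar\nu(\varphi) = \bar\nu(\varphi')$, and
\item their holonomy $G_2$ metrics lie in different connected components of
$\calm(M)$.
\end{enumerate}
\end{mainthm}

The \emph{monodromy group} of a component of $\calt(M)$ is the group of
automorphisms of $H^3(M;\Z)$ induced by diffeomorphisms that preserve the
component.

\begin{mainthm}\label{thm:B}
Let $(M,\varphi)$ be as constructed for Theorem \ref{thm:A}, and let $\calt_0$
be the component of $\calt(M)$ that contains $\varphi$.
\begin{enumerate}
\item There is a non-empty closed oriented submanifold $A^3 \subset M$ such
that every $G_2$-structure representing a point of $\calt_0$ has an associative
isotopic to $A$. In particular, the image of $\calt_0$ in $H^3(M;\R)$ lies in
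the half-space of classes that are positive on $[A]$. The class $[A]$ is not
proportional to the Poincar\'e dual of $p_1(M)$.
\item Infinitely many components of $\calt(M)$ consist of $G_2$-structures
that are homotopic to $\varphi$ and have the same $\bar\nu$-invariant as
$\varphi$.
\item The monodromy group of $\calt_0$ has infinite index in the group of
automorphisms of $H^3(M;\Z)$ induced by diffeomorphisms.
\end{enumerate}
\end{mainthm}

Diffeomorphisms that change the homotopy class of $\varphi$, as in \cite{nu},
also produce infinitely many components of $\calt(M)$. The point of (ii) is that
neither homotopy theory nor $\bar\nu$ can tell our components apart. To our
knowledge, (iii) is the first example of monodromy of infinite index for
holonomy $G_2$.

The mechanism is that an isometry acting trivially on $H^3(M;\R)$ cannot be
destroyed by deforming the metric. This principle is familiar in complex
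geometry. Hassett and Tschinkel \cite{ht} proved the analogous statement for
hyper-K\"ahler manifolds, and Manetti \cite{manetti} used group actions that
survive deformation to disconnect moduli spaces of surfaces. For
$G_2$-manifolds, Crowley, Goette and Hertl \cite{cgh} use the same fact for
isometries isotopic to the identity.

Our contribution is to find such isometries with fixed points, and to compute
with them. Each half of an extra-twisted connected sum has a circle action, and
the two circles can meet in a non-trivial finite group, which then acts on the
whole manifold. A free action of this type is noted in \cite[\S1.3]{xtcs}. We
use a building block with an automorphism of order 4 to obtain an involution
that fixes an associative $A$. The metrics in Theorem \ref{thm:A} are
distinguished by the position of $[A]$ relative to the spin characteristic
class, modulo 24.

The method has limits. It gives nothing for the original rectangular twisted
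connected sums, where the two circles meet trivially. We also do not decide
whether $\calm(M)$ can have infinitely many components: those in
Theorem \ref{thm:B}(ii) all lie over a single component of $\calm(M)$.

\subsection*{Organisation}
The invariants are defined in \S\ref{sec:inv}. In \S\ref{sec:glue} we recall
the gluing construction and describe its symmetries. The two examples are
constructed in \S\ref{sec:ex}, and their topology is computed in
\S\ref{sec:top}. In \S\ref{sec:comp} we rule out further involutions and prove
Theorems \ref{thm:A} and \ref{thm:B}.

\section{Cohomologically trivial isometries}\label{sec:inv}

In this section $M$ is a closed connected 7-manifold with finite fundamental
group. The metric $g_\varphi$ of any torsion-free $G_2$-structure $\varphi$ on
$M$ then has holonomy exactly $G_2$ \cite[Proposition 10.2.2]{joyce}.

\subsection{Deformation invariance}

\begin{defn}
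Let $G(\varphi)$ be the group of isometries of $g_\varphi$ that act trivially
on $H^3(M;\R)$.
\end{defn}

This group is finite, since $g_\varphi$ is Ricci-flat and has no parallel
vector fields. Any isometry sends $\varphi$ to $\pm\varphi$, and
$[\varphi] \neq 0$, so the elements of $G(\varphi)$ preserve $\varphi$.

We need two standard results on structures close to $\varphi$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item (Joyce \cite[\S\S10.3--10.4]{joyce}; see also the appendix of \cite{cgh}.)
Let $S$ be the set of torsion-free $G_2$-structures $\varphi'$ in a small
$C^k$-ball around $\varphi$ that satisfy $\pi_7 d^*\varphi' = 0$. Here $k$ is
large, and the norm and the operators are defined by $\varphi$. Then
$S \to H^3(M;\R)$ is injective. Every torsion-free $G_2$-structure close enough
to $\varphi$ is the pull-back of an element of $S$ by a diffeomorphism close to
the identity.
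\item (Ebin \cite[Theorem 8.1]{ebin}.) If a metric $g'$ is close enough to $g$,
then $\Isom(g')$ is conjugated into $\Isom(g)$ by a diffeomorphism close to the
identity.
\end{enumerate}

\begin{thm}\label{thm:inv}
If $\varphi_0$ and $\varphi_1$ represent points in the same component of
$\calt(M)$, then $G(\varphi_0)$ and $G(\varphi_1)$ are conjugate by a
diffeomorphism isotopic to the identity.
\end{thm}

\begin{proof}
By (a) it is enough to show that $G(\varphi') = G(\varphi)$ for all
$\varphi' \in S$ close to $\varphi$. An element $\sigma \in G(\varphi)$
preserves $\varphi$, so it preserves $S$. Thus $\sigma^*\varphi'$ and
$\varphi'$ are cohomologous elements of $S$, and they are equal. This proves
$G(\varphi) \subseteq G(\varphi')$.

The diffeomorphism in (b) acts trivially on cohomology, so it conjugates
$G(\varphi')$ into $G(\varphi)$. Both groups are finite, so they coincide.
\end{proof}

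\subsection{The fixed associative}

If a non-trivial involution preserves $\varphi$, then its fixed set is a closed
associative submanifold, possibly empty \cite[Proposition 10.8.1]{joyce}. We
orient it so that it is calibrated by $\varphi$.

\begin{cor}\label{cor:inv}
Suppose that $G(\varphi_0)$ contains exactly one element of order 2, with fixed
set $A_0$.
\begin{enumerate}
\item If $\varphi_1$ is in the same component of $\calt(M)$ as $\varphi_0$, then
$G(\varphi_1)$ also contains exactly one element of order 2. Its fixed set $A_1$
is isotopic to $A_0$ as an oriented submanifold.
\item If $g_{\varphi_1}$ is in the same component of $\calm(M)$ as
$g_{\varphi_0}$, then $G(\varphi_1)$ again contains exactly one element of order
2. Its fixed set $A_1$ satisfies $f_*[A_0] = \pm[A_1]$ for some diffeomorphism
$f$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) follows from Theorem \ref{thm:inv}. The orientations agree because, in
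the proof of that theorem, $\varphi'$ is close to $\varphi$ on their common
fixed set.

For (ii), note that $\calm(M)$ is the quotient of $\calt(M)$ by the mapping
class group and the map $\varphi \mapsto -\varphi$. The components of $\calm(M)$
are therefore the images of those of $\calt(M)$. Hence (i) applies to one of
$\pm f^*\varphi_1$, for some diffeomorphism $f$.
\end{proof}

\section{Symmetries of extra-twisted connected sums}\label{sec:glue}

\subsection{Building blocks}

We use building blocks in the sense of \cite[\S2.1]{xtcs}. Such a block is a
simply-connected projective 3-fold $Z$ with torsion-free cohomology, fibred over
$\PP^1$, with a chosen smooth fibre $\Sigma$ that is an anticanonical K3 surface.
The image $N$ of $H^2(Z)$ in $L := H^2(\Sigma)$ is primitive. Put $T := N^\perp$
and $V := Z \setminus \Sigma$. Cohomology has integer coefficients unless stated
otherwise.

All our blocks are blow-ups of a 3-fold $Y$ in the smooth base curve of an
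anticanonical pencil, with $H^2(Y) \to L$ injective. By \cite[\S5]{cym}, $V$ is
then simply-connected with torsion-free cohomology. Moreover $H^2(V) \cong N$,
and restriction to the cross-section $S^1 \times \Sigma$ of the end gives an
exact sequence
\begin{equation}\label{eq:h3v}
0 \to H^3(Z) \to H^3(V) \to T \to 0 .
\end{equation}

Let $s \subset Z$ be a $\PP^1$ fibre of the blow-up. It meets $\Sigma$
transversely in one point. The class $\bar c := c_2(Z) - 24\,PD[s]$ vanishes on
$\Sigma$, so it defines a linear function on $N = H^2(Z)/\Z[\Sigma]$. By
\cite[\S3.1]{xtcs},
\begin{equation}\label{eq:cbar}
\bar c(D) = \big(c_2(Y) + c_1(Y)^2\big) D \quad\text{for } D \in H^2(Y) \cong N .
\end{equation}

\subsection{Gluing}\label{subsec:glue}

We follow \cite[\S1]{xtcs} and \cite[\S1.1]{gn}. Let $Z_\pm$ be blocks with
actions of cyclic groups $\Gamma_\pm$ of order $k_\pm$, which fix $\Sigma_\pm$
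pointwise and act faithfully on the base $\PP^1$. An invariant K\"ahler class
determines an invariant asymptotically cylindrical Calabi-Yau structure
$(\Omega_\pm,\omega_\pm)$ on $V_\pm$ \cite[Theorem D]{hhn}. The \emph{internal}
circle in its cross-section can be given any length.

Let $\Gamma_\pm$ also act freely by rotations on an \emph{external} circle with
coordinate $v_\pm$, and set
\[ M_\pm := (S^1 \times V_\pm)/\Gamma_\pm, \qquad
\varphi_\pm := dv_\pm \wedge \omega_\pm + \re\Omega_\pm . \]
The end of $M_\pm$ has cross-section $T^2_\pm \times \Sigma_\pm$, where $T^2_\pm$
is a flat torus. The external and internal circles give orthogonal primitive
classes $\ext_\pm, \inn_\pm \in H_1(T^2_\pm)$, spanning a sublattice of index
$k_\pm$.

Suppose we have an orientation-reversing isometry $T^2_+ \to T^2_-$ under which
the external circles meet at an angle $\vartheta$, and a
$\vartheta$-hyper-K\"ahler rotation $\Sigma_+ \to \Sigma_-$. These identify the
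two cross-sections with a single $X = T^2 \times \Sigma$. Truncating $M_\pm$ at
length $\ell$ and gluing along $X$ gives a closed manifold $M$, on which
$\varphi_\pm$ patch to a closed $G_2$-structure.

For large $\ell$ this can be corrected to a torsion-free $G_2$-structure
$\varphi_\ell$ \cite[Theorem 5.34]{kovalev}. The correction is $O(e^{-\delta\ell})$
with all derivatives, for some $\delta > 0$, and depends continuously on $\ell$
\cite{glued}. It is obtained by an iteration that involves no choices, so it
has all the symmetries of the patched $G_2$-structure.

\subsection{The two circle actions}

Rotating the external circle defines a circle action on $(M_\pm,\varphi_\pm)$.
On $X$ it is the action by translations of the subgroup
$S^1_\pm := \R\ext_\pm/\Z\ext_\pm$ of $T^2$.

\begin{prop}\label{prop:sym}
Suppose that $\pi_1M$ is finite and $\vartheta \notin \pi\Z$. Then
$S^1_+ \cap S^1_-$, which is cyclic of order $|\det(\ext_+,\ext_-)|$, is a
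subgroup of $G(\varphi_\ell)$.
\end{prop}

\begin{proof}
An element $\sigma \in S^1_+ \cap S^1_-$ acts on both halves, and the actions
agree on the neck. The patching uses a cut-off function of the cylindrical
coordinate, and primitives obtained by integrating in that coordinate. So
$\sigma$ preserves the patched $G_2$-structure, and hence $\varphi_\ell$.

On each of $M_+$, $M_-$ and $X$, $\sigma$ is homotopic to the identity. By the
Mayer-Vietoris sequence it acts unipotently on $H^3(M;\R)$. Since $\sigma$ has
finite order, that action is trivial.
\end{proof}

\begin{rmk}
For the simply-connected examples considered in \cite{xtcs}, the group
$S^1_+ \cap S^1_-$ is trivial unless $\vartheta$ is $\frac\pi3$ or
$\frac{2\pi}3$. In those cases it is the group of order 3 observed in
\cite[\S1.3]{xtcs}, and it acts freely. To get fixed points on a
simply-connected manifold we therefore need a block with $k_+ > 2$.
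\end{rmk}

\section{The examples}\label{sec:ex}

\subsection{A block with an automorphism of order 4}

\begin{constr}\label{constr:block}
Take homogeneous coordinates $(x_0:x_1:x_2)$ on $\PP^2$ and $z$ on $\PP^1$. Let
$P(x_0,x_1;z)$ define a smooth curve of bidegree $(4,4)$ in
$\PP^1 \times \PP^1$. Choose the coordinate $x_0$ so that the quartic $P(0,1;z)$
has distinct roots, and let $Q(z)$ be a generic quartic. Let $Y_+$ be the double
cover
\[ w^2 = P(x_0,x_1;z) + x_2^4\,Q(z) \]
of $\PP^2 \times \PP^1$. It is smooth along $x_2 = 0$ by the choice of $P$, and
elsewhere by Bertini's theorem.

Let $D_1$ and $D_2$ be the pull-backs of the hyperplane classes of $\PP^2$ and
$\PP^1$, so that $-K_{Y_+} = D_1$. Let $Z_+$ be the blow-up of $Y_+$ in the
elliptic curve $\{x_0 = x_2 = 0\}$, and $\Sigma_+$ the proper transform of
$\{x_2 = 0\}$. The map $x_2 \mapsto ix_2$ lifts to an automorphism $\tau$ of
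$Z_+$, generating a group $\Gamma_+$ of order 4.
\end{constr}

\begin{lem}\label{lem:block}\hfill
\begin{enumerate}
\item $Z_+$ is a building block. The lattice $N_+$ has basis $D_1, D_2$, with
$D_1^2 = D_2^2 = 0$ and $D_1D_2 = 2$. Every positive combination of $D_1$ and
$D_2$ is the restriction of an invariant K\"ahler class.
\item $\tau$ fixes $\Sigma_+$ pointwise and acts with order 4 on the base. It
acts freely on $V_+$ away from the fixed set of $\tau^2$, which is a disjoint
union $C = C_1 \sqcup C_2$ of two elliptic curves. It acts trivially on $C_1$,
and on $C_2$ as the covering involution of $z : C_2 \to \PP^1$. For $j = 1,2$
we have $D_1C_j = 0$ and $D_2C_j = 2$.
\item $\bar c_+(D_1) = 24$ and $\bar c_+(D_2) = 12$.
\item The $\tau$-invariant part of $H^3(Z_+;\R)$ has dimension 10.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The branch divisor is ample. By the Lefschetz theorem for cyclic covers
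\cite{cornalba}, $Y_+$ is simply-connected and
$H_2(Y_+) \cong H_2(\PP^2 \times \PP^1)$. In particular $H^3(Y_+)$ is
torsion-free. The K3 surface $\Sigma_+$ is the double cover of
$\PP^1 \times \PP^1$ branched over $P = 0$. The classes $D_1$ and $D_2$ span the
invariant lattice of its covering involution, which is primitive. So $Z_+$ is a
block by \cite[\S3.1]{xtcs}.

Let $\mathbb F_1$ be the blow-up of $\PP^2$ at $(0:1:0)$. Then $Z_+$ is a finite
cover of $\mathbb F_1 \times \PP^1$, so $aD_1 + bD_2 + c\Sigma_+$ is K\"ahler for
all $a,b,c > 0$. These classes are $\tau$-invariant.

(ii) The fibration is given by $x_0/x_2$, which $\tau$ multiplies by $-i$. Apart
from the fibre $x_2 = 0$, the map $\tau^2$ fixes two points of $\mathbb F_1$.
One lies on the exceptional curve, and the other is $(0:0:1)$. Their pre-images
in $Z_+$ are
\[ C_1 = \{w^2 = P(0,1;z)\} \quad\text{and}\quad C_2 = \{w^2 = Q(z)\} . \]
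Clearly $\tau$ fixes $C_1$. Since $w$ has weight 2 in the coordinates $x_j$,
$\tau$ acts on $C_2$ by $w \mapsto -w$. Both curves map to points in $\PP^2$,
and with degree 2 to $\PP^1$.

(iii) Apply \eqref{eq:cbar}. The class $D_1$ is represented by a K3 surface and
$D_1^3 = 0$, which gives 24. The class $D_2$ is represented by a del Pezzo
surface of degree 2 with trivial normal bundle, which gives $10 + 2$.

(iv) A generic divisor of bidegree $(4,4)$ is a family of plane quartics with
$4 \cdot 27$ nodal members, so it has Euler characteristic $-8 + 108 = 100$.
Hence $\chi(Z_+) = \chi(Y_+) = 12 - 100 = -88$. The fixed sets of $\tau^{\pm1}$
and $\tau^2$ in $Z_+$ have Euler characteristics 28 and 24. Therefore
$\chi(Z_+/\Gamma_+) = \quart(-88 + 56 + 24) = -2$. The even Betti numbers of the
quotient add up to 8, so its third Betti number is 10.
\end{proof}

\subsection{Two ordinary blocks}

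Let $\Sigma_- \subset \PP^3$ be a smooth quartic, with hyperplane class $H$. It
is an anticanonical divisor in two Fano 3-folds. One is $\PP^3$ itself, and the
other is the 4-fold cyclic cover of $\PP^3$ branched over $\Sigma_-$, which is a
quartic 3-fold. Blowing up a generic anticanonical curve of $\Sigma_-$ in each
gives blocks $Z_-$ and $Z'_-$ respectively. We equip both with the trivial group
$\Gamma_-$. Both have $N_- = \Z H$ with $H^2 = 4$, and by \cite[Table 1]{xtcs}
\begin{equation}\label{eq:minus}
b_3(Z_-) = b_3(Z_-') = 66, \qquad \bar c_-(H) = 22, \qquad \bar c_-'(H) = 28 .
\end{equation}

\subsection{Matching}

Let $W = N_+ \oplus N_-$, with the form given in the basis $D_1, D_2, H$ by
\begin{equation}\label{eq:W}
\begin{pmatrix} 0 & 2 & 1 \\ 2 & 0 & 2 \\ 1 & 2 & 4 \end{pmatrix} .
\end{equation}
This is even of signature $(2,1)$, so it embeds primitively in $L$
\cite[\S6.2]{xtcs}. The orthogonal projection of $H$ to $N_+ \otimes \R$ is
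\[ \kappa := D_1 + \half D_2 . \]
Since $\kappa^2 = \kappa H = 2$, the angle between $\kappa$ and $H$ is
$\frac\pi4$. The orthogonal complement of $\kappa$ in $N_+$ is spanned by
$2D_1 - D_2$. Put
\[ \Lambda_+ := N_+, \qquad
\Lambda_- := \Z H \oplus \Z(2D_1 - D_2) \cong \gen{4} \oplus \gen{-8} . \]

For this configuration, the matching theorem of \cite[\S6.4]{xtcs} says the
following. Take two families of blocks with polarising lattices $N_\pm$. Suppose
that every K3 surface with Picard lattice $\Lambda_\pm$ is the divisor
$\Sigma_\pm$ of a block in the respective family, and that it can be marked so
that $\kappa$, respectively $H$, is the restriction of a K\"ahler class. Then
some pair of blocks from the two families admits a
$\frac\pi4$-hyper-K\"ahler rotation that induces \eqref{eq:W}.

The hypothesis holds for our blocks. A K3 surface with Picard lattice $N_+$ is a
double cover of $\PP^1 \times \PP^1$ branched over a smooth curve of bidegree
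$(4,4)$, so Construction \ref{constr:block} applies to it. In $\Lambda_-$ all
products are divisible by 4. A K3 surface with that Picard lattice is therefore
a smooth quartic, by \cite[Lemma 4.1]{xtcs}. We fix one such hyper-K\"ahler
rotation and use it for both $Z_-$ and $Z_-'$.

\begin{constr}\label{constr:M}
Let the internal and external circles of $M_-$ have lengths 1 and 2. Let both
circles of $M_+$ have length $2\sqrt2$. Choose the action of $\Gamma_+$ on the
external circle so that $H_1(T^2_+)$ is generated by $\ext_+$ and
$\quart(\ext_+ - \inn_+)$. Then
\begin{equation}\label{eq:torus}
\ext_+ = \ext_- + 2\inn_-, \qquad \inn_+ = \ext_- - 2\inn_-
\end{equation}
defines an orientation-reversing isometry of the tori, with gluing angle
$\frac\pi4$. Let $(M,\varphi_\ell)$ and $(M',\varphi'_\ell)$ be the
extra-twisted connected sums of $Z_+$ with $Z_-$ and with $Z'_-$ respectively.
\end{constr}

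By \eqref{eq:torus}, $\inn_+$ and $\inn_-$ form a basis of $H_1(T^2)$. Since
$\pi_1M_\pm = H_1(T^2)/\Z\inn_\pm$, van Kampen's theorem shows that $M$ and $M'$
are simply-connected. Their metrics thus have holonomy $G_2$.

Also $\det(\ext_+,\ext_-) = \pm2$. Proposition \ref{prop:sym} therefore gives
involutions $\iota \in G(\varphi_\ell)$ and $\iota' \in G(\varphi_\ell')$, which
act on each half by a half-turn of the external circle. This is free on $M_-$,
while on $M_+$ it equals the map induced by $\tau^2$. The fixed set is
\[ (S^1 \times C)/\Gamma_+ \subset M_+ , \]
the disjoint union of a 3-torus and the mapping torus of $-1$ on a 2-torus. We
denote it by $A$ in $M$ and by $A'$ in $M'$.

\begin{lem}\label{lem:nubar}
$\bar\nu(\varphi_\ell) = \bar\nu(\varphi_\ell')$.
\end{lem}

\begin{proof}
Goette and Nordstr\"om \cite{gn} express $\bar\nu$ of an extra-twisted connected
sum in terms of three pieces of data. These are the torus isometry, the
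configuration $N_\pm \subset L$, and the actions of $\Gamma_\pm$ near the
isolated fixed points of their non-trivial elements on $V_\pm$. All three are
the same for $M$ and $M'$.
\end{proof}

\section{Topology}\label{sec:top}

Unless stated otherwise, the arguments in this section apply equally to $M$ and
$M'$.

\subsection{Homology and linking form}

\begin{lem}\label{lem:hom}
$M$ and $M'$ are 2-connected with $b_3 = 97$, and their torsion linking forms
are isometric.
\end{lem}

\begin{proof}
The Wang sequence gives $H_2(M_\pm) \cong H_2(V_\pm) \cong N_\pm^*$. Because $W$
is primitive, $H_2(\Sigma) \to N_+^* \oplus N_-^*$ is onto. The map
$H_1(X) \to H_1(M_+) \oplus H_1(M_-)$ is an isomorphism. So $H_2(M) = 0$ by the
Mayer-Vietoris sequence.

We compute $b_3$ from the same sequence in real cohomology. The cokernel of the
restriction to $H^2(X)$ has dimension $23 - \rk W = 20$. The kernels of
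$H^3(M_\pm) \to H^3(X)$ have dimensions 10 and 66, by \eqref{eq:h3v},
Lemma \ref{lem:block}(iv) and \eqref{eq:minus}. The two images in $H^3(X)$
intersect in a line, as we check in \S\ref{subsec:neck}. Altogether
$b_3 = 20 + 10 + 66 + 1$.

By \eqref{eq:h3v} and primitivity of $N_-$, the map $H_3(X) \to H_3(M_-)$ has
free cokernel, and its kernel is
\[ J := (\ext_- \otimes T_-) \oplus (\inn_- \otimes N_-) . \]
As $H_2(X)$ is torsion-free, the Mayer-Vietoris sequence identifies
$\Tor H_3(M)$ with the torsion of $H_3(M_+)/J$.

Represent two torsion classes by cycles $a$ and $b$ in the interior of $M_+$. For
some $m > 0$ there is a chain $c$ in $M_+$ such that $ma - \partial c$ is a cycle
in $X$ whose class lies in $J$. That cycle bounds in $M_-$, which is disjoint
from $b$. The linking number is therefore $\frac1m\, c \cdot b \in \Q/\Z$. Thus
the linking form depends only on $M_+$ and $J$, which are the same for $M$ and
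$M'$.
\end{proof}

\subsection{Integral classes on the neck}\label{subsec:neck}

We identify $H^3(X)$ with $\Hom(H_1(T^2), L)$, and write $y(\ext_\pm)$ and
$y(\inn_\pm)$ for the values of the restriction of a class $y$ to $X$. Pulling
back to $S^1 \times V_\pm$ and using \eqref{eq:h3v}, we see that every class on
$M_\pm$ satisfies
\begin{equation}\label{eq:images}
y(\ext_\pm) \in N_\pm, \qquad y(\inn_\pm) \in T_\pm .
\end{equation}
Conversely, an element of $H^3(X)$ that satisfies the condition for $M_-$
extends to $M_-$. The same is true for $M_+$ over $\R$.

Suppose $y \in H^3(X;\R)$ satisfies both conditions, and write
$y(\ext_-) = \mu H$. By \eqref{eq:torus}, $y(\ext_+) + y(\inn_+) = 2\mu H$.
Projecting to $N_+ \otimes \R$ gives $y(\ext_+) = 2\mu\kappa$, and hence
$y(\inn_-) = \mu(\kappa - \half H)$. This is indeed orthogonal to $H$, so the
solutions form a line. Since $W$ is primitive, $y$ is integral if and only if
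$\mu$ is an even integer. The integral solutions are thus the multiples of the
class $y_0$ with
\begin{equation}\label{eq:y0}
y_0(\ext_-) = 2H, \qquad y_0(\inn_-) = 2D_1 + D_2 - H, \qquad
y_0(\ext_+) = 4D_1 + 2D_2 .
\end{equation}

\begin{prop}\label{prop:y0}
The image of $H^3(M) \to H^3(X)$ is $\Z y_0$.
\end{prop}

\begin{proof}
It remains to show that $y_0$ extends to $M_+$. Write $V = V_+$ and
$\Gamma = \Gamma_+$. Up to homotopy, $M_+$ is a circle bundle over the Borel
construction of $V$. Its Euler class $\lambda$ is pulled back from a generator of
$H^2(B\Gamma) \cong \Z/4$. In the Gysin sequence
\[ H^3(M_+) \longrightarrow H^2_\Gamma(V)
\stackrel{\lambda}{\longrightarrow} H^4_\Gamma(V) , \]
the first map followed by $H^2_\Gamma(V) \to H^2(V)$ is $y \mapsto y(\ext_+)$.
Choose any equivariant lift of $D_1$. Lift $D_2$ by pulling back the class of a
point under the invariant map $z : V \to \PP^1$. We claim that
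\begin{equation}\label{eq:vanish}
\lambda(4D_1 + 2D_2) = 2\lambda D_2 = 0 \in H^4_\Gamma(V) .
\end{equation}

First restrict to $C$, using Lemma \ref{lem:block}(ii). On $C_1$ the class $D_2$
is twice the class of a point, so $2\lambda D_2 = 0$ there. On $C_2$ it is the
push-forward of 1 from an orbit with stabiliser of order 2. On that orbit
$2\lambda = 0$, so $2\lambda D_2$ vanishes on $C_2$ too. Hence $2\lambda D_2$ is
the image of a class $\alpha \in H^4_\Gamma(V,C)$. Since $2\lambda D_2$ is
torsion, $\alpha$ evaluates to zero on $\Sigma$.

Let $U$ be obtained from $V$ by truncating the end and removing an invariant
tubular neighbourhood of $C$. Then $\Gamma$ acts freely on $U$. Let
$B \cong S^1 \times \Sigma$ be the outer boundary component of $U/\Gamma$. By
excision and Lefschetz duality,
\[ H^4_\Gamma(V,C) \cong H_2(U/\Gamma, B) . \]
As $C$ has codimension 4, $U$ is simply-connected and $H_2(U) \cong H_2(V)$. The
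map $H_2(\Sigma) \to H_2(V)$ is onto. So is $H_2(U) \to H_2(U/\Gamma)$, because
its cokernel is the group homology $H_2(\Gamma) = 0$. It follows that
$H_2(U/\Gamma,B) \to H_1(B) \cong \Z$ is injective. This map is dual to
evaluation on $\Sigma$. Therefore $\alpha = 0$, which proves \eqref{eq:vanish}.

We obtain $y_+ \in H^3(M_+)$ with $y_+(\ext_+) = y_0(\ext_+)$. The difference
$y_0 - y_{+|X}$ vanishes on $\ext_+$. Since $\ext_+ - \inn_+ = 4\inn_-$, its value
on $\inn_+$ is $4t$ for some $t \in L$. By \eqref{eq:images}, $t \in T_+$.

Choose a pre-image of $t$ in $H^3(V)$ under \eqref{eq:h3v}, and pull it back to
$S^1 \times V$. Its transfer to $M_+$ takes the values 0 on $\ext_+$ and $4t$ on
$\inn_+$. Adding this to $y_+$ gives an extension of $y_0$.
\end{proof}

\subsection{The spin characteristic class and the fixed set}

Let $p(M) \in H^4(M)$ be the spin characteristic class, so $2p(M) = p_1(M)$.

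\begin{prop}\label{prop:p}
Suppose $y$ is an integral class of degree 3 on $M$ or $M'$ that restricts to
$jy_0$ on $X$. Then $y$ evaluates to $2j$ on $A$ or $A'$ respectively, and
\[ \gen{p(M)\, y, [M]} \equiv -2j, \qquad
\gen{p(M')\, y, [M']} \equiv -14j \pmod{24} . \]
In particular, for both manifolds the greatest divisor of $p$ modulo torsion is
2.
\end{prop}

\begin{proof}
The fixed set is covered four times by $S^1 \times C$. By
Lemma \ref{lem:block}(ii) and \eqref{eq:y0}, the value of $y$ on it is
\[ \quart\, y(\ext_+) \cdot [C] = \quart\, j\, (4D_1 + 2D_2)(C_1 + C_2) = 2j . \]

For $p$ we use a real version of the patching map of \cite[\S7.3]{xtcs}. Let
$\alpha_\pm \in H^4(Z_\pm;\R)$ have the same restriction to $\Sigma$. Represent
them by invariant closed forms that near $\Sigma$ are pull-backs of a single form
on $\Sigma$. These define forms on $M_\pm$ that agree on the neck. The resulting
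class $\Phi(\alpha_+,\alpha_-) \in H^4(M;\R)$ is independent of the choices,
because $H^3(\Sigma) = 0$. We need three properties of $\Phi$.

First, give $Z_\pm$ invariant metrics that are products on neighbourhoods
$\Delta \times \Sigma$ of $\Sigma$, where $\Delta$ is a disc with a cylindrical
collar. With suitable circle lengths and the same metric on $\Sigma$, they patch
to a metric on $M$. The Pontrjagin forms of $Z_\pm$ are pull-backs from $\Sigma$
on these neighbourhoods. Since $c_1(Z_\pm)^2 = 0$, we have
$p_1(Z_\pm) = -2c_2(Z_\pm)$. Thus in real cohomology
\[ p(M) = -\Phi\big(c_2(Z_+), c_2(Z_-)\big) . \]

Second, the spheres $s_\pm \subset Z_\pm$ are $\Gamma_\pm$-invariant. After an
isotopy of the gluing map they meet $\Sigma$ in the same point. The solid tori
$(S^1 \times (s_\pm \cap V_\pm))/\Gamma_\pm$ then join up to a closed 3-manifold
that is Poincar\'e dual to $\Phi(PD[s_+], PD[s_-])$. So this class is integral.

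Third, if $\alpha_\pm$ vanish on $\Sigma$, then they have representatives with
compact support in $V_\pm$. Integrating over $S^1 \times V_\pm$ gives
\[ \gen{\Phi(\alpha_+,\alpha_-)\, y, [M]}
= \quart\, \alpha_+(y(\ext_+)) + \alpha_-(y(\ext_-)) . \]
Both terms have the same sign because each half is oriented by
$dv_\pm \wedge \omega_\pm^3$.

Now write $c_2(Z_\pm) = \bar c_\pm + 24\,PD[s_\pm]$. By \eqref{eq:y0} and
Lemma \ref{lem:block}(iii),
\[ -\gen{p(M)\, y, [M]} \equiv
j\big(\quart(4 \cdot 24 + 2 \cdot 12) + 2\bar c_-(H)\big)
= j\big(30 + 2\bar c_-(H)\big) \pmod{24} . \]
By \eqref{eq:minus} the coefficient of $j$ is 74 for $M$ and 86 for $M'$. These
are congruent to 2 and 14.

Finally, $j = 1$ occurs by Proposition \ref{prop:y0}. The class $p$ evaluates to
$-24$ on a K3 surface $\Sigma$ in the neck. So its greatest divisor modulo
torsion is $\gcd(2,24) = \gcd(14,24) = 2$.
\end{proof}

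\subsection{Classification}

We recall what we need from Crowley and Nordstr\"om \cite{7class,nu}; see also
\cite[\S7.8]{xtcs}. Let $M$ be a closed oriented 2-connected 7-manifold, with
linking form $b$ on $\Tor H^4(M)$. The class $p(M)$ is even. To each
$\eta \in H^4(M)$ with $2\eta = p(M)$ there is associated a quadratic refinement
$q^\eta$ of $b$ with $q^\eta(-x) = q^\eta(x)$. If $2t = 0$, then
\begin{equation}\label{eq:q}
q^{\eta+t} = q^\eta + b(\,\cdot\,,t) .
\end{equation}
Any one $q^\eta$ determines the whole family of refinements used in
\cite{7class}.

When the greatest divisor of $p(M)$ modulo torsion is 2, the Eells-Kuiper
invariant carries no further information, and $\xi$ is determined by $\nu$. In
that case \cite[Theorems 1.2 and 1.3]{7class} and \cite[Theorem 6.9]{nu} read as
follows.

\begin{thm}\label{thm:class}
Let $M_1$ and $M_2$ be closed 2-connected 7-manifolds with $G_2$-structures
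$\varphi_1$ and $\varphi_2$ that have the same $\nu$-invariant. Suppose that
$p(M_i) = 2\eta_i$ with $\eta_i$ primitive modulo torsion. Let
$F : H^4(M_2) \to H^4(M_1)$ be an isomorphism that takes $\eta_2$ to $\eta_1$ and
$q^{\eta_2}$ to $q^{\eta_1}$. Then $F = f^*$ for an orientation-preserving
diffeomorphism $f : M_1 \to M_2$ such that $f^*\varphi_2$ is homotopic to
$\varphi_1$.
\end{thm}

\begin{cor}\label{cor:diffeo}
There is an orientation-preserving diffeomorphism $f : M \to M'$ such that
$f^*\varphi_\ell'$ is homotopic to $\varphi_\ell$.
\end{cor}

\begin{proof}
The $\nu$-invariants agree by Lemma \ref{lem:nubar}, since
$\nu \equiv \bar\nu + 24 \bmod 48$. Choose $\eta$ and $\eta'$ with
$p(M) = 2\eta$ and $p(M') = 2\eta'$. They are primitive modulo torsion by
Proposition \ref{prop:p}.

Identify the torsion subgroups by an isometry, using Lemma \ref{lem:hom}. The
difference $q^{\eta'} - q^\eta$ is then a homomorphism to $\Q/\Z$ that is
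invariant under $x \mapsto -x$. So it equals $b(\,\cdot\,,t)$ for some $t$ with
$2t = 0$. By \eqref{eq:q}, we may replace $\eta$ by $\eta + t$ and assume that
$q^\eta = q^{\eta'}$.

We can split
\begin{equation}\label{eq:split}
H^4(M) = \Z\eta \oplus \Z^{96} \oplus \Tor H^4(M) ,
\end{equation}
and similarly for $M'$. The resulting isomorphism satisfies the hypotheses of
Theorem \ref{thm:class}.
\end{proof}

\section{Components of the moduli space}\label{sec:comp}

\subsection{Uniqueness of the involution}

To apply Corollary \ref{cor:inv} we must exclude other involutions on one of the
two manifolds. We do this for $M$, where $Z_-$ is the blow-up of $\PP^3$ in a
smooth intersection $C_-$ of two quartics.

\begin{lem}\label{lem:rigid}
Let $\sigma$ be an automorphism of $(M_-,\varphi_-)$. Suppose that $\sigma$ acts
trivially on the subspace $H^3(Z_-;\R)$ of $H^3(M_-;\R)$. Then $\sigma$ is a
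rotation of the external circle.
\end{lem}

\begin{proof}
The parallel vector fields on $M_- = S^1 \times V_-$ are the multiples of
$\partial_{v_-}$. So $\sigma$ is the product of a map $v_- \mapsto \pm v_- + c$
and an isometry $\sigma_V$ of $V_-$. This isometry satisfies
$\sigma_V^*\omega_- = \pm\omega_-$, with the same sign, and
$\sigma_V^*\re\Omega_- = \re\Omega_-$.

The subspace $H^3(Z_-;\R) \cong H^1(C_-;\R)$ is the image of compactly supported
cohomology in $H^3(V_-;\R)$. It is non-zero and carries a non-degenerate
intersection form. As $\sigma_V$ acts trivially on it, $\sigma_V$ preserves the
orientation. So the sign is $+$, and $\sigma_V$ is holomorphic.

On the end, $\sigma_V$ is asymptotic to an isometry of the cylinder
$\R \times S^1 \times \Sigma_-$. Any such isometry is a product of isometries of
$\R \times S^1$ and $\Sigma_-$. Hence $\sigma_V$ extends continuously to $Z_-$,
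and the extension is holomorphic by Riemann's theorem.

Let $H \in H^2(Z_-)$ be the pull-back of the hyperplane class. Since $\sigma_V$
preserves the K\"ahler class of $V_-$, we have $\sigma_V^*H = H + n[\Sigma_-]$
for some $n$. Taking cubes gives $1 = 1 + 12n$, so $n = 0$. Therefore $\sigma_V$
is induced by a projective transformation of $\PP^3$ that preserves $C_-$.

That transformation acts trivially on $H^1(C_-;\R)$. As $C_-$ has genus greater
than 1, it is fixed pointwise. Since $C_-$ is irreducible and spans $\PP^3$,
$\sigma_V$ is the identity.
\end{proof}

\begin{prop}\label{prop:unique}
For all large $\ell$, $\iota$ is the only element of order 2 in
$G(\varphi_\ell)$.
\end{prop}

\begin{proof}
Suppose instead that there are elements $\sigma_\ell \neq \iota$ of order 2 in
$G(\varphi_\ell)$, for a sequence $\ell \to \infty$. Fix base points
$x_\pm \in M_\pm$. Up to a bounded additive error, $(M, g_{\varphi_\ell})$ is
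isometric to an interval with end points $x_\pm$. So $\sigma_\ell(x_-)$ lies
within bounded distance of $x_-$ or of $x_+$.

After passing to a subsequence, $\sigma_\ell$ converges smoothly on compact sets
to an isomorphism $\sigma$ from $(M_-,\varphi_-)$ to $(M_-,\varphi_-)$ or to
$(M_+,\varphi_+)$. The second case is impossible, as $b_2(M_-) = 1$ and
$b_2(M_+) = 2$.

The classes in $H^3(Z_-;\R)$ have compactly supported representatives on $M_-$,
so they extend to $M$. There they are fixed by $\sigma_\ell$. On any compact
truncation of $M_-$, the map $\sigma_\ell$ is homotopic to $\sigma$ once $\ell$
is large. Hence $\sigma$ satisfies the hypothesis of Lemma \ref{lem:rigid}, and
it is a rotation of the external circle. Since $\sigma^2 = 1$, it is the identity
or the half-turn.

Let $\rho_\ell$ be $\sigma_\ell$ in the first case and $\sigma_\ell\iota$ in the
second. Then $\rho_\ell$ is a non-trivial element of $G(\varphi_\ell)$, and it
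converges to the identity on compact subsets of $M_-$. Its order is bounded,
because $|G(\varphi_\ell)|$ is independent of $\ell$ by Theorem \ref{thm:inv}.

For large $\ell$, the $\rho_\ell$-orbit of $x_-$ is therefore small, and its
centre of mass is a fixed point of $\rho_\ell$. The derivative at that point has
bounded order and tends to the identity, so eventually it equals the identity.
Then $\rho_\ell = 1$, a contradiction.
\end{proof}

\subsection{Proofs of the main theorems}

Fix a large $\ell$ and put $\varphi := \varphi_\ell$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Identify $M'$ with $M$ by the diffeomorphism from Corollary \ref{cor:diffeo}, and
put $\varphi' := \varphi'_\ell$. Then (i) holds by that corollary, and (ii) by
Lemma \ref{lem:nubar}.

By Proposition \ref{prop:p}, the class $p(M) + PD[A]$ is divisible by 24 modulo
torsion. Suppose the two metrics lie in the same component of $\calm(M)$. By
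Proposition \ref{prop:unique} and Corollary \ref{cor:inv}(ii), $\iota'$ is then
the only element of order 2 in $G(\varphi')$, and some diffeomorphism takes $[A]$
to $\pm[A']$. Diffeomorphisms preserve $p$. So one of the two classes
\[ p(M') \pm PD[A'] \]
is divisible by 24 modulo torsion.

By Proposition \ref{prop:y0} there is $y \in H^3(M')$ that restricts to $y_0$. By
Proposition \ref{prop:p}, the two classes evaluate on $y$ to $-14 \pm 2$ modulo
24. Neither value is zero, so the metrics lie in different components.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Proposition \ref{prop:unique} and Corollary \ref{cor:inv}(i), every
$G_2$-structure representing a point of $\calt_0$ has a unique cohomologically
trivial involution. Its fixed set is an associative isotopic to $A$. The value of
the class of the $G_2$-structure on $[A]$ is the volume of that associative, so
it is positive.

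In particular, $[A]$ is not torsion. The associative $A$ is disjoint from a K3
surface in the neck, on which $p(M)$ is non-zero. So $PD[A]$ and $p(M)$ are
linearly independent in real cohomology. This proves (i).

It follows that $PD[A]$ has a non-zero component in the summand $\Z^{96}$ of
\eqref{eq:split}. Its orbit under $GL(96,\Z)$ is therefore infinite. Apply
Theorem \ref{thm:class} with $(M_1,\varphi_1) = (M_2,\varphi_2) = (M,\varphi)$.
It shows that each element of $GL(96,\Z)$, extended by the identity on the other
two summands, is induced by an orientation-preserving diffeomorphism $f$ with
$f^*\varphi$ homotopic to $\varphi$. We also have
$\bar\nu(f^*\varphi) = \bar\nu(\varphi)$.

The unique involution in $G(f^*\varphi)$ has fixed set $f^{-1}(A)$. By
Corollary \ref{cor:inv}(i), the homology class of this fixed set depends only on
the component of $\calt(M)$. It takes infinitely many values as $f$ varies, which
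proves (ii).

Finally, the same corollary shows that the monodromy group of $\calt_0$ fixes
$[A]$. The orbit of $[A]$ under all diffeomorphisms is infinite, even modulo
torsion. This proves (iii).
\end{proof}

\end{document}
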